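# Hilbert's sixteenth problem for plane curves, up to a constant factor in the degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to an absolute constant factor, the least degree of a nonsingular real plane algebraic curve with any prescribed arrangement of ovals. It is max_m m√N_m, where N_m is the largest number of nests of depth m lying outside one another. The lower bound is a new restriction, and it also holds for real pseudoholomorphic curves. Consequently every smooth real pseudoholomorphic curve of degree d has the same real scheme as an algebraic curve of degree O(d). We also show that most arrangements of l ovals are realized in degree O(√l).

## 1. Introduction

A *real scheme* is an isotopy class of finite unions of disjoint embedded circles in ℝP². The two-sided circles are *ovals*. The first part of Hilbert's sixteenth problem asks which real schemes are realized by nonsingular real algebraic curves of degree d. Such a curve has a one-sided component exactly when d is odd, so the scheme determines the parity of d.

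The same question is asked for *real pseudoholomorphic curves*. These are smooth, conjugation-invariant, J-holomorphic curves in ℂP², where J is tamed by the Fubini–Study form and conjugation is J-antiholomorphic. They include the nonsingular real algebraic curves.

A *nest of depth m* is a sequence of m ovals, each inside the preceding one. The *height* h(O) of an oval O is the largest depth of a nest whose outermost oval is O. For a real scheme S with at least one oval, put

$$N_m(S)=\#\{O: h(O)=m\},\qquad \kappa(S)=\max_{m\ge1}\ m\sqrt{N_m(S)} .$$

Ovals of equal height have disjoint interiors, and N_m is the largest number of nests of depth m lying outside one another. Thus N_m is non-increasing in m, and κ does not increase when ovals are deleted.

**Theorem.** *Let S be a real scheme with at least one oval.*

*(a) If S is realized by a real pseudoholomorphic curve of degree d, then d ≥ κ(S)/5. Equivalently, for every m such a curve has at most 25(d/m)² nests of depth m lying outside one another.*

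*(b) S is realized by a nonsingular real algebraic curve of every degree d ≥ 2¹⁷κ(S) of the correct parity.*

**Corollary 1.** *The real scheme of a real pseudoholomorphic curve of degree d is realized by a nonsingular real algebraic curve of degree at most 10⁶d. So is every scheme obtained from it by deleting ovals.*

By Itenberg and Shustin [IS], this applies to combinatorial patchworks on non-convex triangulations.

**Corollary 2.** *For every ε>0 there is K such that, for every l≥1, at least a fraction 1−ε of the real schemes consisting of l ovals are realized by nonsingular real algebraic curves of degree at most K√l.*

So Harnack's bound gives the right order of the degree for a typical scheme.

### Previous results

The realizable schemes are classified only for d≤7; see [Vi]. For a scheme with l ovals and deepest nest of depth h, the theorems of Harnack and Bézout give d ≥ max(√(2l), 2h). The inequalities of Petrovsky and Arnold [Ar] improve this only by a bounded factor. In the other direction, a union of circles gives degree 2l, or 2l+1 in the odd case. Santos [Sa] extended this to nodal curves.

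Orevkov and Kharlamov [OK] proved that exp(Θ(d²)) schemes are realized in degree d. They also showed that a scheme within Harnack's bound, with h below a fixed multiple of d, satisfies the usual Bézout restrictions from auxiliary curves through given points. In [KO] they improved the upper count using Arnold's inequalities.

I know of no earlier result determining the order of the least degree for all schemes. For example, take t nests of depth t lying outside one another. The bounds above place the least degree between a multiple of t and 2t². The Theorem shows that it has order t^{3/2}.

Pseudoholomorphic and algebraic realizability are known to differ for affine sextics [FOS], for complex orientations [O3], and for a patchworked quartic relative to the coordinate axes [O4]. Whether they differ for real schemes of smooth curves in ℝP² is an open problem [O3, §2]. **I do not settle that same-degree question.** Corollary 1 shows that the two least degrees differ by at most a constant factor. The constants have not been optimized.

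### Method

For (a), we choose an auxiliary curve by the Borsuk–Ulam theorem, in the spirit of the polynomial ham sandwich theorem of Stone and Tukey. For each nest, this curve either meets all its ovals or has four nested ovals of its own within the nest. Bézout's theorem limits the first case. Arnold's inequalities, applied to the auxiliary curve, limit the second. The pseudoholomorphic version uses a pencil of lines, as in Orevkov's braid method [O1], and a ∂̄-equation for Weierstrass polynomials, an idea of Siebert and Tian [ST].

For (b), we build the scheme from coarse scales to fine ones by repeatedly doubling a nodal curve. Iterated doubling was used by Orevkov [O2] to produce many non-empty ovals. Here the curve also carries a scaffold along which an arbitrary scheme can be drawn.

## 2. The lower bound for algebraic curves

A *flexible curve* of degree d [Vi, §1] is a smooth, closed, connected, oriented, conjugation-invariant surface in ℂP² of degree d and genus (d−1)(d−2)/2. Its tangent planes along the real part must be equivariantly deformable to the complexified tangent lines of the real part. Nonsingular real algebraic curves are flexible. We use two classical facts, valid for all flexible curves [Ar; Vi, §3].

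* **Harnack.** There are at most (d−1)(d−2)/2+1 real components, hence at most d²/2 ovals.
* **Arnold.** If d=2k, at most (k−1)(k−2)+1 ovals are non-empty, that is, contain other ovals.

Let A be a nonsingular real algebraic curve of degree d, and let n=2k<d. Regard a real form P of degree n as a function on ℝP² by dividing it by the k-th power of the sum of squares of the coordinates. These forms have three properties.

**(P1)** An odd continuous map from the space of forms to ℝ^q, where q<(k+1)(2k+1), vanishes at some P≠0.

**(P2)** A nonzero P has zeros on at most kd ovals of A.

**(P3)** Suppose we are given nested pairs of ovals of A such that P is positive on one oval of each pair and negative on the other. Then some flexible curve of even degree at most n has, for each pair, an oval separating its two members.

Property (P1) is the Borsuk–Ulam theorem. Property (P2) follows from Bézout's theorem, since A is irreducible, n<d, and P has an even number of zeros on each oval, counted with multiplicity. For (P3), take the zero set of a small generic perturbation of P.

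**Proof of (a) from (P1)–(P3).** Put N=N_m and suppose that m√N>5d. Intersecting with a line gives m≤d, so N>25. Harnack's bound gives mN≤d²/2, so m>50 and N≤d²/100. Put k=⌈√(2N)⌉. Then 2k≤0.29d+2<d.

Choose N nests O_{a,1},…,O_{a,m}, for 1≤a≤N, lying outside one another. Define

$$\sigma_{a,i}(P)=\begin{cases}\min_{O_{a,i}}P&\text{if }P>0\text{ on }O_{a,i},\\ \max_{O_{a,i}}P&\text{if }P<0\text{ on }O_{a,i},\\ 0&\text{otherwise.}\end{cases}$$

These functions of P are continuous and odd. Since 4N≤2k², property (P1) gives P≠0 with

$$\sum_{i=1}^m i^{\,t}\,\sigma_{a,i}(P)=0\qquad(1\le a\le N,\ \ t=0,1,2,3).\tag{1}$$

For each a, the sequence (σ_{a,i})_i is either zero or has at least four sign changes. Otherwise some polynomial in i of degree at most three would have the same sign as every nonzero term, contradicting (1).

Let U be the number of nests whose sequence is nonzero. Each such nest has five ovals on which P has constant, alternating signs. By (P3), a single flexible curve of even degree at most 2k has four nested ovals within each of these nests. Three of the four are non-empty. Arnold's inequality gives

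$$3U\le (k-1)(k-2)+1\le (k-1)^2<2N .$$

So more than N/3 nests have a zero of P on every oval. By (P2), mN/3<kd. Therefore

$$m\sqrt N<3d\left(\sqrt2+N^{-1/2}\right)<5d,$$

a contradiction. ∎

## 3. The lower bound for pseudoholomorphic curves

We replace forms by solutions of a nonlinear equation and prove (P1)–(P3) for them. Throughout, "real" means compatible with conjugation.

Fix p>2. We use the *similarity principle*: a W^{1,p} function s of one complex variable with |∂̄s|≤C|s| almost everywhere is locally a holomorphic function times a nowhere vanishing continuous function. See [MS, Chapter 2 and Appendix E] for this and for the local intersection theory of J-curves.

**Lemma 1.** *Let J be a real almost complex structure on ℂP², homotopic to the standard one through real structures. A smooth closed real J-holomorphic surface whose components all have positive degree is a flexible curve.*

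*Proof.* Two components would have positive intersection number, so the surface is connected. The adjunction formula gives its genus. If ℓ is the tangent line to the real part and J_t is the homotopy, then ℓ⊕J_tℓ is the required deformation. ∎

The space of tame real structures is contractible, so real pseudoholomorphic curves are flexible. In particular they are connected and satisfy Harnack's bound.

### 3.1. A normal form

For a real point o, identify ℂP²∖{o} with the total space of π: 𝒪(1)→ℂP¹. Write x for a local base coordinate and y for a linear fibre coordinate.

Let β be a smooth, real, compactly supported section of π*(Λ^{0,1}⊗𝒪(1)). Let J_β be the almost complex structure whose (0,1)-vectors are spanned by

$$\partial_{\bar y}\quad\text{and}\quad \partial_{\bar x}+\beta(x,y)\,\partial_y .$$

It is standard near o, and the structures J_{tβ} join it to the standard one. The fibres of π are J_β-holomorphic. A graph y=u(x) is J_β-holomorphic exactly when ∂̄u=β(x,u).

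**Lemma 2.** *Every real pseudoholomorphic curve of degree d has the same real scheme as a connected smooth real J_β-curve A⊂ℂP²∖{o}, for some β, such that π|_A is a branched covering of degree d.*

*Proof.* Choose a real point o off the curve and a real J-line L₀ missing o. By Gromov [Gr], the J-lines through o fibre ℂP²∖{o} smoothly over L₀. Each fibre is biholomorphic to ℂ, with origin on L₀. This gives a smooth complex line bundle of degree one with an antilinear involution. An invariant connection makes it a real holomorphic line bundle, so it is equivariantly isomorphic to 𝒪(1). Transport the curve by this isomorphism.

The curve meets the fibres positively. Near a tangency with a fibre, in centred coordinates, it is a smooth graph

$$x=\Lambda(y^e)+O(|y|^{e+1}),\qquad e\ge2,\quad \Lambda\in GL^+(2,\mathbb R).$$

In particular there are finitely many tangencies. Cut off the remainder in a small disc. In a smaller disc, replace Λ by a family in GL⁺(2,ℝ) that varies slowly with log|y| and is constant and complex linear near y=0. The projection remains an orientation-preserving local diffeomorphism for y≠0.

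Make these changes symmetrically at conjugate points. At a real point Λ is diagonal, and we join it to ±Id through diagonal matrices. The real branch remains a graph over the real y-axis, so the real scheme is unchanged.

The new surface A is complex near the critical points of π|_A, and elsewhere it is locally a graph y=u(x). Thus ∂̄u is a smooth section along A that vanishes near the critical points. Extend it with compact support and average under conjugation to obtain β. ∎

### 3.2. Auxiliary curves

Fix A and β as in Lemma 2, and let n=2k<d. Let 𝒳 be the Banach space of expressions

$$P(x,y)=\sum_{i=0}^n a_i(x)\,y^{n-i},$$

where a_i is a continuous real section of 𝒪(i). Such a P is a section of 𝒪(n) over ℂP²∖{o}. As before, it defines a function on ℝP²∖{o}.

For a polynomial g(y) of degree at most n, with roots y_i listed with multiplicity, put

$$B_x(g)=-\sum_i\beta(x,y_i)\,\frac{g(y)}{y-y_i},\qquad B_x(0)=0 .$$

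This is continuous at every g≠0, because roots that escape to infinity leave the support of β. It satisfies B_x(λg)=λB_x(g). Hence it is continuous everywhere, and |B_x(g)|≤C|g|.

Call P∈𝒳 a *solution* if its coefficients are in W^{1,p} and

$$\bar\partial P=B(P).\tag{2}$$

The equation does not depend on the holomorphic trivialization.

**Proof of (P1).** Let φ: 𝒳→ℝ^q be odd, continuous and bounded on the unit ball, as the map in (1) is. We find a nonzero solution with φ(P)=0.

The subspace H⊂𝒳 with holomorphic coefficients has dimension (k+1)(2k+1)>q. Choose a linear injection ι: ℝ^q→H, and let Π be the L²-projection onto H for real metrics. Since H¹(ℂP¹,𝒪(i))=0 for i≥0, the operator ∂̄ has a bounded real right inverse T: L^p→W^{1,p} with ΠT=0. As an operator from C⁰ to C⁰, T is compact. Thus

$$\Psi(P)=P-\Pi P-TB(P)+\iota\varphi(P)$$

is an odd compact perturbation of the identity. Its values lie in the proper closed subspace ker Π⊕ι(ℝ^q).

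If Ψ had no zero on the unit sphere, its Leray–Schauder degree would be odd, by Borsuk's theorem [De, §8]. Its image would then contain a neighbourhood of 0, which is impossible. So Ψ(P)=0 for some P≠0. Applying Π gives φ(P)=0. Then P=ΠP+TB(P), so P is a solution. ∎

**Proof of (P2).** The map π is holomorphic on the Riemann surface A. The restriction s=P|_A is a W^{1,p} section of π*𝒪(n), which has degree nd. On a sheet y=u(x) of A, equation (2) gives

$$\bar\partial s=\sum_i\big(\beta(x,u)-\beta(x,y_i)\big)\left.\frac{P(x,y)}{y-y_i}\right|_{y=u}.$$

Since β is Lipschitz, |∂̄s|≤C|s|.

If s vanished identically, P(x,·) would have d>n roots for almost every x, so P would be zero. Thus s has finitely many zeros, of positive orders with sum nd. On an oval, s changes sign exactly at the zeros of odd order. Hence each oval containing a zero contributes at least two to this sum. ∎

**Proof of (P3).** Let P≠0 be a solution.

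*Step 1: the zero set.* Let n′ be the degree of P in y, and let c(x) be its leading coefficient. Since B lowers the degree in y, c is a holomorphic section of 𝒪(n−n′). Let r be the largest number of distinct roots of P(x,·) at points with c(x)≠0. Let Ω be the open set where c≠0 and this number is attained.

Locally on Ω the distinct roots u_1,…,u_r have constant multiplicities. They are in W^{1,p} by Cauchy's integral formula. Dividing (2) by P and comparing residues in y gives

$$\bar\partial u_i=\beta(x,u_i).$$

In particular the u_i are smooth. Now list all n′ roots y_i with multiplicity and put

$$\delta=c^{2n}\sum_{|I|=r}\ \prod_{i<j,\ i,j\in I}(y_i-y_j)^2 .$$

This is a polynomial in the coefficients of P, and it is nonzero exactly on Ω. There it is a locally constant multiple of c^{2n}∏_{i<j}(u_i−u_j)², so |∂̄δ|≤C|δ|. The same inequality holds almost everywhere off Ω, because weak derivatives vanish almost everywhere on a zero set. By the similarity principle, the complement of Ω is finite.

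Near x₀∉Ω, substitute x−x₀=t^e so that all the u_i become single-valued for t≠0. Both cu_i and ∂̄u_i are bounded. So u_i is a meromorphic function plus a W^{1,p} function. If u_i has a pole, it leaves the support of β and is meromorphic near t=0. It follows that

$$P=(x-x_0)^{\mu}\big(g(y)+o(1)\big)$$

for a nonzero polynomial g and an integer μ≥0. We give the fibre over x₀ multiplicity μ. The order of c at x₀ equals μ plus the number of poles over x₀, counted with orders and multiplicities.

Over Ω the zero set is a finite covering. The closure in ℂP² of any component of this covering has positive degree, equal to its number of sheets plus its number of poles. Thus the whole zero cycle, including fibres and multiplicities, has degree n′+deg c=n.

*Step 2: making the singularities analytic.* For the bounded branches near x₀, the similarity principle gives

$$u_i-u_j=t^{\nu_{ij}}(c_{ij}+o(1)),\qquad c_{ij}\ne0 .$$

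Put ν_{ii}=∞. For each ν, the condition ν_{ij}≥ν is an equivalence relation. Define polynomials

$$\eta_i(t)=u_i(0)+\sum_{\nu\ge1}t^\nu\ \operatorname*{average}_{j:\ \nu_{ij}\ge\nu}\ \lim_{\tau\to0}\frac{u_i(\tau)-u_j(\tau)}{\tau^{\nu}} .$$

Then η_i−η_j has the same leading term as u_i−u_j. Replace u_i by (1−χ)u_i+χη_i, where χ(|t|) is a cutoff with small support that equals 1 near 0. The branches remain distinct for t≠0. This operation commutes with the deck transformations of t↦t^e, and we perform it compatibly with conjugation.

Keep only the components of odd multiplicity, each taken once. We obtain a real cycle Z of even degree at most n. It is a reduced complex analytic curve near o and near the exceptional fibres, and elsewhere it is locally a graph. As in Lemma 2, it is holomorphic for some J_{β′} that is standard near its singular points.

*Step 3: smoothing.* Near each singular point, replace the reduced local equation g=0 by g=εχ. Here χ is a cutoff equal to 1 near the point, ε is small, and the choices are compatible with conjugation. The result is a smooth real surface Σ. Where χ is not constant, its tangent planes are arbitrarily close to complex lines. So Σ is holomorphic for a real structure C⁰-close to J_{β′}. Each component of Σ is homologous to a sum of components of Z and has positive degree. By Lemma 1, Σ is flexible if it is nonempty.

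All the changes take place in arbitrarily small neighbourhoods of finitely many points, each of which is o or a zero of P. Before making them, join the two ovals of each given pair by a path in the annulus between them. Choose the paths to avoid these points and to be transverse to the real zero set of P. Then make the changes away from the paths and from the given ovals.

Along a path, P changes sign exactly at the branches of odd multiplicity. So ℝΣ crosses the path an odd number of times and misses the boundary of the annulus. Some component of ℝΣ is therefore essential in the annulus. This is the required oval. ∎

The argument of §2 now proves part (a) in full.

## 4. Doubling a subgraph of a nodal curve

We use Brusotti's theorem [Br]. Let f=0 be a reduced real plane curve whose complex singular points are all nodes. For forms near f, the critical values near the nodes are independent local coordinates. This has two consequences.

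* The forms retaining all the nodes make up a smooth submanifold. Its tangent space consists of the forms vanishing at the nodes.
* One can smooth all the non-real nodes and, independently at each real node, either keep it or smooth it in either of the two ways.

If the original complex curve minus the kept nodes is connected, the perturbed curve has connected smooth locus and is irreducible.

Call a real curve *good* if it is irreducible, its real part lies in ℝ², and all its complex singular points are real nodes with real branches.

Let G⊂ℝ² be a finite graph with vertices of valency between one and four. Let M be a finite set of points of valency two. The *double* D(G,M) is the boundary of a thin regular neighbourhood of G, modified in two ways:

* at each four-valent vertex the boundary strands continue straight through, forming the pattern # with four crossings;
* at each point of M the two parallel strands cross once.

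If G is connected, has a four-valent vertex and has no three-valent vertex, then D(G,M) is connected.

**Lemma 3.** *Let C be a good curve of degree n with v nodes and connected real part. Let G⊂ℝC be a nonempty finite union of closed arcs, with e vertices of valency one. Let M consist of r points of valency two. If*

$$n^2\ge10\,(v+e+r),$$

*then D(G,M) is isotopic to the real part of a good curve of degree 2n.*

*Proof.* Slide the points of M off the nodes of C. Regard ℝC as a graph whose vertices are its nodes and the endpoints of G. Choose a spanning tree of the connected quotient graph ℝC/G, and choose one point on each remaining edge of the quotient. This gives a set Y of at most 2v+e points. Cutting ℝC at Y leaves G with trees attached, each at one point.

*A parallel curve.* Let f define C, and let W be the space of real forms of degree n vanishing at its nodes. Then

$$\dim W/\langle f\rangle= n(n+3)/2-v\ \ge\ 2|M\cup Y| .$$

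Take disjoint small arcs around the points of M∪Y. Since C is irreducible, no nonzero element of W/⟨f⟩ vanishes on an arc. We can therefore choose two points in each arc so that all the evaluation functionals are independent. Hence some h∈W changes sign in every one of these arcs. This is an open condition on h.

On the normalization of C, remove one copy of each preimage of a node from the linear system cut out by W⊗ℂ. The remaining system has no base points. Indeed, W contains the products of linear forms with first partial derivatives of f. Some such product is nonzero at any given smooth point, and some vanishes to order exactly one on any given branch of a node. By Bertini's theorem, we may choose h to vanish simply on each branch of each node and to have n²−2v further zeros on C, all simple.

Brusotti's theorem gives a real family f_ε=f+εh+O(ε²) of good curves C_ε retaining all v nodes. Near a node choose real analytic coordinates with f=uw. Then h=au+bw+⋯ with ab≠0. Since the node is retained,

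$$\varepsilon^{-2}f_\varepsilon(\varepsilon u,\varepsilon w)\longrightarrow (u+b)(w+a).$$

So C∪C_ε forms a # there, and two of its four crossings belong to C∩C_ε. There is also one transverse intersection near each further zero of h. These account for all n² intersections.

Thus C∪C_ε is nodal. Its real part is the double of ℝC, with the two strands crossing at the further real zeros of h. We may take M∪Y to be among these zeros.

*Smoothing.* Consider the thin strips between parallel strands, and apply Brusotti's theorem as follows.

1. Keep the crossings at M, and keep the pattern # at each four-valent vertex of G.
2. At each point of Y, smooth the crossing so as to cut the strip.
3. At the remaining zeros of h away from the nodes, smooth the crossing so as to leave the strip unbroken.
4. At every other #, each of the four crossings lies between two adjacent strips. Smooth three crossings so as to join those strips, and smooth the fourth the other way. This produces the boundary of a regular neighbourhood of the vertex.
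5. Smooth all non-real nodes.

Apart from the kept crossings, the result bounds a regular neighbourhood of ℝC cut at Y. Retracting the attached trees gives an isotopy to D(G,M). At most 2v+r<n² points of C∩C_ε were kept, so the new curve is irreducible. ∎

## 5. The upper bound

Ignore the one-sided component for now, and regard S as a set of ovals. Write κ=κ(S). The *depth* dp(O) of an oval is one plus the number of ovals surrounding it. Its *children* are the ovals immediately inside it.

### 5.1. Coarse versions of the scheme

Put S_{−1}=S_0=S. For j≥1 put

$$S_j=\{O\in S:\ 8^j\mid \operatorname{dp}(O),\ \ h(O)>8^{j-1}\}.$$

Then S_j⊂S_{j−1}, and we claim that

$$|S_j|\le 2\kappa^2\,64^{\,1-j}\qquad(j\ge-1).\tag{3}$$

For j≤0 this follows from |S|=Σ_m N_m≤κ²π²/6. For j≥1 put m=8^{j−1}. Start at O∈S_j and repeatedly pass to a child of largest height. Among the first m ovals of this sequence, one has height divisible by m. That oval determines O, because O is the unique oval equal to it or surrounding it whose depth is obtained by rounding its depth down to a multiple of 8^j. Hence |S_j|≤Σ_{t≥1}N_{tm}≤2κ²/m², which is (3).

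Choose distinct numbers 0<a_O<b_O so that the intervals [a_O,b_O] are nested or disjoint just as the interiors of the ovals are. The boundaries of the rectangles

$$R_O=[a_O,b_O]\times[-1-h(O),\,1+h(O)]$$

realize S. Put X_j={0}∪{a_O,b_O : O∈S_j}. For j≥0, let G_j be the union of:

* three horizontal segments, on y=−1, y=0 and y=1, extending beyond all the abscissae in X_0;
* the boundaries ∂R_O for O∈S_j;
* the vertical *chords* {x}×[−3/2,3/2], for x=0 and for x∈X_{j−1}∖X_j.

The graph G_j is connected. It has 3|X_{j−1}| four-valent vertices, no three-valent vertices, and at most 8|X_{j−1}| endpoints.

**Lemma 4.** *Let j≥1 and M=(X_{j−2}∖X_{j−1})×{0}. Put*

$$D_1=D(G_j,M),\qquad D_2=D(D_1,\varnothing),\qquad D_3=D(D_2,\varnothing).$$

*Then D_3 contains a subgraph isotopic to G_{j−1}.*

*Proof.* Write R^s for the rectangle R enlarged by s on every side. For small δ>0 we can draw D_3 so that it contains:

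* horizontal segments on y=±(1+tδ), and the boundaries ∂R_O^{tδ} for O∈S_j, for t=0,…,7;
* the chords of G_j;
* four horizontal segments very close to y=0, and, at each abscissa of M, a short vertical segment crossing all four.

For the last item, consider the two strands of D_1 along y=0. Draw one straight, and let the other cross it vertically at each point of M. The next two doublings replace each strand by four parallel copies.

Put u=8^{j−1}. For E∈S_{j−1}, write uniquely

$$\operatorname{dp}(E)=8uq-ut,\qquad q\ge1,\quad 0\le t\le7 .$$

Define

$$\Delta_E=\big([a_E,b_E]\times[-1-t\delta,\,1+t\delta]\big)\ \cup\ \bigcup_O R_O^{t\delta},$$

where O runs over the ovals of S_j of depth 8uq that are equal to E or inside E. If E∈S_j, then Δ_E=R_E. Otherwise the two ends of Δ_E lie on chords of G_j. In both cases Δ_E is a disc lying over [a_E,b_E], and its boundary is contained in D_3.

If two ovals of S_{j−1} lie outside one another, their discs lie over disjoint intervals. Suppose instead that E′∈S_{j−1} lies inside E and has parameters q′,t′. We check that Δ_{E′}⊂int Δ_E.

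* If q′=q, then t′<t, and the inclusion follows from the definition.
* If q′>q, then dp(E′)≥8uq+u. The oval O of depth 8uq surrounding E′ has height greater than u, so O∈S_j. It is equal to E or inside E. For small δ we have Δ_{E′}⊂int R_O⊂int Δ_E.

So the curves ∂Δ_E are disjoint. Each crosses a thin strip around y=0 vertically at a_E and b_E. Outside that strip it consists of one arc above and one arc below.

Take these curves and three of the four central horizontal segments. Add the chord at x=0 and the short vertical segments at the abscissae of M. A system of disjoint arcs in a half-plane is determined up to isotopy by the pairing of its endpoints. So this union is isotopic to G_{j−1}. ∎

### 5.2. Proof of (b)

Let L≥2 be the least integer with 8^{L−2}≥κ, and put d_j=128·8^{L−j}. We prove the following by descending induction on j=L,…,0.

> There is a good curve C_j of degree d_j, with at most 192|X_{j−1}| nodes, whose real part is connected and contains an isotopic copy of G_j.

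*Base.* All heights are at most κ, so S_{L−1} and S_L are empty. Thus G_L is one segment crossed by three disjoint segments. A copy of it lies in the union of two ellipses meeting in four real points. Add a generic curve of degree 124 without real points, and smooth all the non-real nodes. This gives C_L.

*Step.* Put Q=64^{L−j}, so that d_j²=16384Q. By (3),

$$|X_{j-1}|\le5Q,\qquad |X_{j-2}|\le257Q .$$

Apply Lemma 3 to the copy of G_j in ℝC_j, with M as in Lemma 4. This is allowed, because

$$10(v+e+r)\le10\big(200|X_{j-1}|+|X_{j-2}|\big)\le12570\,Q<d_j^2 .$$

We obtain a good curve of degree 2d_j with connected real part D_1. Its number of nodes is

$$12|X_{j-1}|+|M|\le12|X_{j-2}|\le3084\,Q<(2d_j)^2/10 .$$

Apply Lemma 3 twice more, each time to the whole real part and with no marked points. Each application multiplies both the number of nodes and the square of the degree by four, so the hypothesis persists. We get a good curve of degree 8d_j=d_{j−1}, with connected real part D_3 and at most 192|X_{j−2}| nodes. By Lemma 4 we can take it as C_{j−1}.

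*Extracting S.* The graph G_0 contains all the ∂R_O and the horizontal segment on y=0. For each oval O of odd depth, define a connected subgraph K_O⊂G_0 as follows.

* If O is empty, K_O is a short segment of y=0 inside R_O.
* Otherwise K_O consists of the ∂R_E for the children E of O, together with the segments of y=0 joining consecutive ones.

The K_O are disjoint and have no four-valent vertices. The boundary of a regular neighbourhood of K_O consists of one outer circle, corresponding to O, and one inner circle for each child of O. Thus the double of ⋃K_O, with no marked points, realizes exactly S.

The graph ⋃K_O has at most 2|S|≤|X_0| endpoints. Since |X_0|=|X_{−1}|≤5·64^L, we have 10·193|X_0|<d_0², and Lemma 3 applies. It gives a good curve without nodes, hence a nonsingular curve, realizing S in degree

$$2d_0=2^{14}\,8^{L-2}<2^{17}\kappa .$$

If the original scheme has a one-sided component, multiply the equation by that of the line at infinity. To reach any larger degree of the same parity, multiply by a positive definite form. A small generic perturbation makes the complex curve nonsingular and preserves the real scheme. ∎

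## 6. Proofs of the corollaries

**Corollary 1.** Schemes without ovals are realized in degree one or two. Otherwise part (a) gives κ≤5d, and deleting ovals does not increase κ. Part (b) gives a realization in degree at most 5·2¹⁷d+1≤10⁶d. ∎

**Corollary 2.** Schemes consisting of l ovals correspond to unlabelled rooted trees with N=l+1 vertices. The ovals correspond to the non-root vertices. Write |τ| for the number of vertices of a rooted tree τ, and measure its height h(τ) in vertices. Below, C denotes absolute constants.

We use two known facts.

* The number t_N of such trees satisfies t_N∼cρ^{−N}N^{−3/2} and Σt_Nρ^N=1, where ρ=0.338… [Ot].
* Their mean height is O(√N) [DG].

We first show that

$$p_m:=\sum_{h(\tau)=m}\rho^{|\tau|}\le C/m^2.\tag{4}$$

Put e_m=Σ_{h(τ)>m}ρ^{|τ|}. The generating function of all trees satisfies Pólya's equation y(z)=z·exp(Σ_i y(z^i)/i). The generating functions of trees of height at most m satisfy y_{m+1}(z)=z·exp(Σ_i y_m(z^i)/i). Divide these equations at z=ρ. Since a tree of height greater than m has more than m vertices, we get

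$$e_{m+1}=1-\exp(-x_m),\qquad e_m\le x_m\le(1+\rho^m)e_m .$$

The inequality 1/(1−e^{−x})≥1/x+1/2 gives

$$\frac1{e_{m+1}}\ge\frac1{(1+\rho^m)e_m}+\frac12 .$$

Since ∏(1+ρ^m) converges, e_m≤C/m. Also p_{m+1}=e_m−e_{m+1}≤e_m²/2. This proves (4).

Suppose a tree with N vertices has N_m≥2r. The subtrees hanging from its vertices of height m are disjoint. Remove the r smallest; their total size s is at most N/2. Fix a numbering of the vertices of each possible remaining tree. The original tree is then determined by the remaining tree and a multiset of r pairs, each consisting of a number in {1,…,N} and a tree of height m.

For s≤N/2 we have t_{N−s}≤Cρ^s t_N. So a uniformly random tree satisfies

$$\Pr(N_m\ge2r)\le C\,[w^r]\prod_{h(\tau)=m}\big(1-w\rho^{|\tau|}\big)^{-N}\le C\,2^{-r}\exp(CN/m^2).\tag{5}$$

The last step evaluates the product at w=2 and uses 2ρ<1 and (4).

Choose b so that the height exceeds b√N with probability at most ε/2. For each power of two m≤b√N, apply (5) with r=⌈λN/m²⌉. The numbers N/m² form a geometric progression bounded below by b^{−2}. So for large λ, independent of N, these probabilities sum to at most ε/2.

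Outside these events, m²N_m≤2(λ+b²)N for every power of two m. Since N_m is non-increasing, κ²≤8(λ+b²)N. Part (b) of the Theorem completes the proof. ∎
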